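\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{procedure}{Procedure}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\la}{\operatorname{la}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{Linear $k$-arboricity and decompositions into tree forests with polylogarithmic error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear $k$-arboricity $\la_k(G)$ is the least number of forests, made of paths with at most $k$ edges, into which a graph $G$ can be decomposed. We prove that $\la_k(G)\le\frac{k+1}{2k}\Delta+O(\log^3\Delta)$ for every graph of maximum degree $\Delta$, uniformly in $k$. This establishes a 1982 conjecture of Habib and P\'eroche up to a polylogarithmic additive error. Even for $k=2$, the previous error was of order $\sqrt{\Delta\log\Delta}$. We also prove that, for any fixed tree $T$ on $t$ vertices, $G$ decomposes into $\frac{t}{2(t-1)}\Delta+O(\log^2\Delta)$ forests whose components are subtrees of $T$. Both main terms are best possible for every regular graph.
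\end{abstract}

\section{Introduction}

Let $T$ be a tree with $t\ge2$ vertices. A graph is a \emph{$T$-forest} if each of its components is isomorphic to a subtree of $T$. We write $a_T(G)$ for the least number of $T$-forests into which the edges of $G$ can be partitioned. A $T$-forest on $n$ vertices has at most $(t-1)n/t$ edges, with equality exactly for $T$-factors. Hence every $\Delta$-regular graph satisfies
\begin{equation}\label{lower}
a_T(G)\ge\frac{t}{2(t-1)}\Delta.
\end{equation}
For $T=K_2$, Vizing's theorem shows that this is correct to within one. When $T$ is the path with $k$ edges, $a_T(G)$ is the \emph{linear $k$-arboricity} $\la_k(G)$. In 1982, Habib and P\'eroche \cite{HP} conjectured that the counting bound is essentially always attained: for $k\ge2$, a graph with $n$ vertices and maximum degree $\Delta$ should satisfy
\begin{equation}\label{hp}
\la_k(G)\le\left\lceil\frac{\Delta n+1}{2\lfloor kn/(k+1)\rfloor}\right\rceil,
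\end{equation}
with the $+1$ omitted when $\Delta=n-1$. The right side is $\frac{k+1}{2k}\Delta+O(1)$. (A small additive correction is unavoidable: two disjoint copies of $K_7$ violate \eqref{hp} for $k=2$.) The cubic case was studied by Bermond, Fouquet, Habib and P\'eroche \cite{BFHP} and by Thomassen \cite{Th}. In 2001, Alon, Teague and Wormald \cite{ATW} proved that
\[
\la_k(G)\le\frac{k+1}{2k}\Delta+O\big(\sqrt{k\Delta\log\Delta}\big)\qquad(2\le k<\sqrt\Delta).
\]
To our knowledge, this is still the best general bound for fixed $k$.

More is known when the lengths of the paths are unrestricted, where \eqref{hp} becomes the Linear Arboricity Conjecture. Alon \cite{Al} proved that conjecture asymptotically. The additive error was reduced to $O(\Delta^{2/3-\gamma})$, for some $\gamma>0$, by Ferber, Fox and Jain \cite{FFJ}, to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle \cite{LP}, and to $O(\log n)$ by Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{CDG}. For a general fixed tree, Kelmans, Mubayi and Sudakov \cite{KMS} found almost spanning $T$-tilings in all regular graphs of large degree. Bal, Frieze, Krivelevich and Loh \cite{BFKL} covered almost all edges of random and pseudo-random graphs by edge-disjoint $T$-factors.

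Our starting point is the method of \cite{BFKL}. One divides the vertices into classes, lays copies of $T$ over the classes, packs matchings between adjacent classes, and glues the matchings together. With random classes, as also in \cite{ATW,KMS}, this loses a square root: already inside a clique, the sizes of two classes differ by about $\sqrt\Delta$. In this paper we choose the classes by a discrepancy argument. Individual degrees still fluctuate by a square root, but the \emph{average} fluctuation over a neighborhood is only logarithmic, and this suffices for the matchings. The first application reduces our problems to bipartite graphs.

\begin{maintheorem}\label{bip}
Every $d$-regular graph has a spanning bipartite subgraph in which all degrees are $d/4+O(\log d)$.
\end{maintheorem}

With this in hand, we show that \eqref{lower} is nearly exact for every fixed tree.

\begin{maintheorem}\label{trees}
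Let $T$ be a fixed tree with $t\ge2$ vertices. Every graph $G$ of maximum degree $\Delta\ge2$ satisfies
\[
a_T(G)\le\frac{t}{2(t-1)}\Delta+O_T(\log^2\Delta).
\]
\end{maintheorem}

If $G$ is regular, counting components shows that all but $O_T(n\log^2\Delta)$ edges then lie in full copies of $T$. So the packing theorem of \cite{BFKL} needs no pseudo-randomness, provided that near-factors are accepted in place of factors.

The proof of Theorem \ref{trees} loses something at every edge of $T$, which is too costly for long paths. We remove this dependence by assembling each path from a hierarchy of blocks, with only a bounded number of block types on each level.

\begin{maintheorem}\label{paths}
There is an absolute constant $C$ such that, for every $k\ge1$, every graph $G$ of maximum degree $\Delta\ge2$ satisfies
\[
\la_k(G)\le\frac{k+1}{2k}\Delta+C\log^3\Delta.
\]
\end{maintheorem}

Thus \eqref{hp} holds up to an additive $O(\log^3\Delta)$, simultaneously for all $k$ and $n$. The substance of the theorem is the range $k=o(\Delta/\log^3\Delta)$. There the term $\Delta/(2k)$ dominates the error, and the paths must have average length $(1-o(1))k$. We do not obtain a bounded error, although we expect one.

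\begin{conjecture}
The error terms in Theorems \ref{trees} and \ref{paths} can be replaced by $O_T(1)$ and $O(1)$, respectively.
\end{conjecture}

Throughout, $d$ is sufficiently large and $L=\log d$. We write $\Gamma(v)$ for the neighborhood of $v$, $\deg(v)$ for its degree, and $d_A(v)=|\Gamma(v)\cap A|$. If $w$ assigns weights to edges, $w(v)$ is the total weight at $v$. The Euclidean norm is $|\cdot|$, and $\norm{\cdot}$ is the maximum norm.

\section{Concentration and discrepancy inequalities}

Besides the local lemma and the edge-coloring theorems of K\H{o}nig and Vizing, we use three standard facts.
\begin{enumerate}
\item[\textbf{F1}] A graph of maximum degree at most $d$ is a subgraph of a $d$-regular graph, which can be taken bipartite if the original graph is.
\item[\textbf{F2}] If the edges of a bipartite graph have weights $w(e)\in[0,1]$, then some spanning subgraph has degree $\lfloor w(v)\rfloor$ or $\lceil w(v)\rceil$ at every $v$. If $w(v)\le1$ for all $v$, then $w$ is a convex combination of matchings.
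\item[\textbf{F3}] (Mendelsohn--Dulmage.) If one matching covers a set on one side of a bipartite graph, and another covers a set on the other side, then a single matching covers both sets.
\end{enumerate}
We also quote three results. The first is a case of \cite[Theorem 10.24]{OD}, and the second is due to \v{S}id\'ak \cite{Si}.

\begin{theorem}\label{hyper}
Let $j\in\{1,2\}$. Let $f$ be a sum of terms, each depending on at most $j$ of a family of independent uniform variables in $\{1,2,3\}$. For $\lambda\ge17$,
\[
\mathbb P\big[|f|>\lambda(\mathbb E f^2)^{1/2}\big]\le\exp(-\lambda^{2/j}/20).
\]
\end{theorem}

\begin{theorem}\label{sidak}
If $(g_0,\dots,g_s)$ is a centered Gaussian vector and $c_0,\dots,c_s>0$, then the event $\{|g_0|\le c_0\}$ is nonnegatively correlated with $\{|g_i|\le c_i\text{ for }1\le i\le s\}$.
\end{theorem}

The third comes from Karingula and Lovett's simplification \cite[Lemma 1.4]{KL} of the proof of the Koml\'os conjecture by Guo, Fang and Lu.

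\begin{theorem}\label{kl}
Let $P$ be a finitely supported distribution on $\R^n$ with mean zero, and let $v_1,\dots,v_s\in\R^n$. Suppose that, for each $i$, the total variation distance between $P$ and its translate by $6v_i$ is at most $1/3$. Then some signed sum $\sum_i\pm v_i$ lies in the convex hull of the support of $P$.
\end{theorem}

From these we derive our rounding tool. It is a local form of Banaszczyk's bound on discrepancy by the factorization norm (see \cite{Ba,MNT}): the logarithm counts only the constraints that involve a single variable.

\begin{lemma}\label{round}
Let $\Omega$ be finite, $p\in[0,1]$ and $N\ge2$, and let $v_\omega$, $\omega\in\Omega$, be vectors with $|v_\omega|\le M$. Consider finitely many linear forms in variables $\xi_\omega$, each either \emph{direct}, of the shape $\sum_\omega c_\omega\xi_\omega$, or \emph{indirect}, of the shape $\ip{r}{\sum_\omega\xi_\omega v_\omega}$. Suppose that each variable has a nonzero coefficient in at most $N$ forms. Then there is $\xi\in\{-p,1-p\}^\Omega$ for which every direct form is $O(|c|\sqrt{\log N})$ and every indirect form is $O(M|r|\sqrt{\log N})$.
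\end{lemma}

\begin{proof}
Replace $v_\omega$ by $(u_\omega,v_\omega/M)/\sqrt2$, where the $u_\omega$ are new coordinate vectors. After rescaling, we may then assume that all forms are indirect, that $M=1$, and that all $r$ are unit vectors.

We first find signs with small discrepancy. Put $\lambda=1+\sqrt{2\log(40N)}$ and
\[
\mathcal K=\{z:|\ip rz|\le\lambda\text{ for all }r\}.
\]
Let $g$ be a standard Gaussian vector conditioned on $\mathcal K$, with density $f$. By Theorem \ref{sidak}, each $|\ip gu|$ is stochastically dominated by its unconditioned counterpart. Let $h=v_\omega/10$. If $z,z+h\in\mathcal K$, then $f(z+h)/f(z)\ge1-|\ip zh|-|h|^2/2$. At most $N$ of the vectors $r$ are not orthogonal to $h$. So the total variation distance between $g$ and $g+h$ is at most
\[
\mathbb P[g+h\notin\mathcal K]+\mathbb E|\ip gh|+\frac{|h|^2}2
\le2Ne^{-(\lambda-1)^2/2}+\frac1{10}+\frac1{200}<\frac15.
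\]

We discretize as in \cite{KL}. Take rational vectors $v'_\omega$ very close to $v_\omega$, condition $g$ on a large centered ball, and round it to a fine cubic lattice containing all $v'_\omega/10$. Translation is continuous in $L^1$, and rounding commutes with lattice translations. We thus obtain a symmetric, finitely supported distribution, within distance $1$ of $\mathcal K$, whose translates by $v'_\omega/10$ are at total variation distance at most $1/3$ from it. Theorem \ref{kl}, applied to the vectors $v'_\omega/60$, gives signs for which all the forms are $O(\lambda)$. The same holds for every subset of $\Omega$.

Finally we round digit by digit, following \cite{LSV}. Give every element the value $p'$, a very close approximation to $p$ that is a multiple of $2^{-j}$. For $i=j,\dots,1$, use such signs to add $\pm2^{-i}$ to the values that are odd multiples of $2^{-i}$. The values end in $\{0,1\}$, and each form changes by $O(\lambda\sum_i2^{-i})=O(\lambda)$. Let $\xi_\omega$ be the final value minus $p$.
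\end{proof}

In all our applications $N\le d^3$, so $\sqrt{\log N}=O(\sqrt L)$.

\section{Proof of Theorem \ref{bip}}

Let $G$ be $d$-regular, and put $\delta=\sqrt{L/d}$. We would like to choose a cut by Lemma \ref{round}, but one of the quantities to be controlled is quadratic in the signs. It can be handled by linear constraints if the graph is tripartite, so we arrange this first.

\begin{lemma}\label{tri}
There are a partition $V(G)=V_1\cup V_2\cup V_3$ and nonnegative edge weights $w$, vanishing inside the parts, such that $w(e)\le(3/2+o(1))/d$ for all edges and $w(u)=1+O(\delta^2)$ for all vertices.
\end{lemma}

\begin{proof}
Give the vertices independent uniform labels $\chi(v)\in\{1,2,3\}$, and let $V_i=\chi^{-1}(i)$. Put $\eta_j(v)=\mathbf1[\chi(v)=j]-1/3$ and $o=(1/3,1/3,1/3)$. The vector $a(u)$ of label frequencies in $\Gamma(u)$ satisfies $a(u)-o=d^{-1}\sum_{v\in\Gamma(u)}\eta(v)$. Define also
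\[
S_{jj'}(u)=\frac1{d^2}\sum_{v\in\Gamma(u)}\sum_{v'\in\Gamma(v)}\eta_j(v)\eta_{j'}(v').
\]
Terms with different unordered pairs $\{v,v'\}$ are orthogonal, so $\mathbb ES_{jj'}(u)^2\le2/d^2$. By Theorem \ref{hyper}, with probability at least $1-d^{-5}$ we have
\begin{equation}\label{labels}
a(u)=o+O(\delta),\qquad S_{jj'}(u)=O(\delta^2)\quad\text{for all }j,j'.
\end{equation}
This event depends only on labels within distance two of $u$. By the local lemma, we may fix labels for which \eqref{labels} holds at every $u$.

For probability vectors $a,b$ near $o$, let $\Phi_{ii}(b,a)=0$ and
\[
\Phi_{ij}(b,a)=\frac1{b_ia_j}\left(\frac{2b_i+b_j+2a_j+a_i}{3}-\frac12\right)\qquad(i\ne j).
\]
These are smooth functions, equal to $3/2$ at $(o,o)$ when $i\neq j$. Direct calculation gives
\begin{equation}\label{coupling}
\Phi_{ij}(b,a)=\Phi_{ji}(a,b),\qquad\sum_ja_j\Phi_{ij}(b,a)=1.
\end{equation}
Set $w(uv)=\Phi_{\chi(u)\chi(v)}(a(v),a(u))/d$. This is symmetric in $u$ and $v$ by \eqref{coupling}, and it has the required size.

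It remains to compute $w(u)$. Let $i=\chi(u)$, and let $\gamma_j$ be the gradient of $\Phi_{ij}(\cdot,o)$ at $o$, taken within the simplex. Differentiating the second identity in \eqref{coupling} gives $\sum_j\gamma_j=0$, so $\gamma_{\chi(v)}=\sum_j\eta_j(v)\gamma_j$. By Taylor's theorem,
\begin{align*}
w(u)&=\sum_ja_j(u)\Phi_{ij}(o,a(u))+\frac1d\sum_{v\in\Gamma(u)}\ip{\gamma_{\chi(v)}}{a(v)-o}+O(\delta^2)\\
&=1+\sum_{j,j'}(\gamma_j)_{j'}S_{jj'}(u)+O(\delta^2)=1+O(\delta^2).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{bip}]
Take the partition and weights of Lemma \ref{tri}, with $w(uv)=0$ for non-edges. We choose signs $\sigma(v)=\pm1$ on $V_1$, $V_2$ and $V_3$ in turn. Write $\varphi_i(u)=\sum_{v\in V_i}w(uv)\sigma(v)$.

At step $i$, apply Lemma \ref{round} with $\Omega=V_i$, $p=1/2$ and $\sigma=2\xi$. The vector attached to $x$ is $(w(xy))_y$, of length $O(d^{-1/2})$. We obtain, for all vertices $u$ and all $j<i$,
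\begin{align*}
\varphi_i(u)&=O(\delta),&\sum_{v\in V_i}w(uv)\sigma(v)\varphi_j(v)&=O(\delta^2),\\
\sum_vw(uv)\varphi_i(v)&=O(\delta^2),&\sum_{v\in V_j}w(uv)\sigma(v)\varphi_i(v)&=O(\delta^2).
\end{align*}
The forms in the first row are direct, with $|c|=O(d^{-1/2})$ and $|c|=O(\delta d^{-1/2})$ respectively. Those in the second row are indirect, with $|r|=O(d^{-1/2})$.

Let $\varphi=\varphi_1+\varphi_2+\varphi_3$. Since $\varphi_i$ vanishes on $V_i$, it follows that $\varphi=O(\delta)$, and that both $\sum_vw(uv)\varphi(v)$ and $\sum_vw(uv)\sigma(v)\varphi(v)$ are $O(\delta^2)$. Define
\[
w'(uv)=w(uv)\big(1-\sigma(u)\sigma(v)\big)\big(1+\sigma(u)\varphi(u)+\sigma(v)\varphi(v)\big).
\]
These weights lie in $[0,4/d]$ and are supported on the cut given by $\sigma$. Moreover,
\begin{align*}
w'(u)&=\big(w(u)-\sigma(u)\varphi(u)\big)\big(1+\sigma(u)\varphi(u)\big)+\sum_vw(uv)\big(\sigma(v)-\sigma(u)\big)\varphi(v)\\
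&=1+O(\delta^2).
\end{align*}
Now apply \textbf{F2} to the cut, with weights $dw'/4$.
\end{proof}

\section{Proof of Theorem \ref{trees}}

Let $\rho=2(t-1)/t\in[1,2)$ be the average degree of a $T$-factor. It is enough to make efficient progress in bipartite graphs.

\begin{lemma}\label{reduce}
Let $c,C,d_0>0$ and $a\ge1$. Suppose that, for all $d\ge d_0$, every bipartite graph of maximum degree at most $d$ contains $N\ge cd$ edge-disjoint $T$-forests whose removal leaves maximum degree at most $d-\rho N+C\log^ad$. Then every graph $G$ of maximum degree $\Delta\ge2$ has $a_T(G)\le\Delta/\rho+O(\log^{a+1}\Delta)$. The implied constant depends only on $c,C,d_0,a$.
\end{lemma}

\begin{proof}
Let $\Delta$ be large. By \textbf{F1} we may assume that $G$ is regular. Apply the hypothesis to the subgraph from Theorem \ref{bip}, with $d$ its maximum degree. The degrees in this subgraph differ by $O(\log\Delta)$, so what remains of $G$ has maximum degree at most
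\[
\Delta-\rho N+O(\log^a\Delta)\le(1-c/5)\Delta.
\]
After $O(\log\Delta)$ repetitions the degree is bounded, and Vizing's theorem finishes the decomposition. Summing the decreases in degree gives the bound.
\end{proof}

We now define the regularity that will replace the regular pairs of \cite{BFKL}. From here on, $H$ is a bipartite graph with sides $X,Y$ and maximum degree at most $d$, and $Z\subseteq V(H)$. The set $Z$ is needed only in the next section.

A \emph{cell} is a subset $A$ of one side, together with an assigned number $\alpha\in[L^2/d,1]$ called its \emph{density}. Put $\delta_A=\sqrt{L/(\alpha d)}$, and note that $\delta_A=o(1)$. For cells $A\subseteq X$ and $B\subseteq Y$ of densities $\alpha$ and $\beta$, and for $x\in X$ and $y\in Y$, define
\[
e_A(y)=\frac{d_A(y)-\alpha\deg(y)}{\alpha d},\qquad
\zeta_A(y)=\frac{d_{A\cap Z}(y)}{\alpha d},\qquad
g_{A,B}(x)=\frac1{\beta d}\sum_{y\in\Gamma(x)\cap B}e_A(y).
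\]
The same definitions apply with the sides exchanged. The cells $X$ and $Y$ have density $1$, so $e_X=e_Y=0$.

\begin{definition}
A family of cells is \textbf{$K$-balanced} if, for each of its cells $A$ and each of its cells $B$ on the other side,
\[
\norm{e_A}\le K\delta_A,\qquad\norm{\zeta_A}\le\tfrac14+K\delta_A,\qquad\norm{g_{A,B}}\le K^2\delta_A(\delta_A+\delta_B).
\]
\end{definition}

Here $K$ will always be a constant. The next lemma splits cells while keeping them balanced. We state it for two cells that are split together, because later the two ends of a path will have to make the same choice. To split a single cell $A$, take $\Omega=A_1=A_2=A$.

\begin{lemma}\label{split}
Fix $F\geq1$ and $p_0>0$, and let $p_0\le p\le1-p_0$. Let $A_1,A_2$ be cells on one side, each with an injection into a finite set $\Omega$. Let $\mathcal B$ consist of at most $F$ cells on the other side, and suppose that all these cells have $\norm e\le1$.

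Then $\Omega$ has a partition into two parts with the following property. Each $A\in\{A_1,A_2\}$, of density $\alpha$, is divided by the partition into two cells, to which we assign densities $p\alpha$ and $(1-p)\alpha$. Either of them, say $A'$, satisfies
\begin{equation}\label{incr}
\begin{aligned}
e_{A'}&=e_A+O(\delta_{A'}),&\zeta_{A'}&=\zeta_A+O(\delta_{A'}),\\
g_{A',B}&=g_{A,B}+O(\delta_{A'}^2),\qquad&g_{B,A'}&=g_{B,A}+O(\delta_{A'}\norm{e_B})
\end{aligned}
\end{equation}
for all $B\in\mathcal B$, with constants depending only on $F$ and $p_0$.

Consequently, if $K\ge K_0(F,p_0)$ and $A_1,A_2$ belong to a $K$-balanced family of at most $F$ cells, the partition can be chosen so that the family stays $K$-balanced when the new cells are added.
\end{lemma}

\begin{proof}
Say $A_1,A_2\subseteq X$. Every vertex has at most $2\alpha d$ neighbors in a cell of density $\alpha$ with $\norm e\le1$. We apply Lemma \ref{round}, and let the first part consist of the elements with $\xi_\omega=1-p$. When $A\in\{A_1,A_2\}$ is fixed and $a\in A$, write $\xi_a$ for the variable of the image of $a$.

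For every $A$, $B\in\mathcal B$ and $y\in Y$, use the three direct forms
\[
\sum_{a\in\Gamma(y)\cap A}\xi_a,\qquad\sum_{a\in\Gamma(y)\cap A\cap Z}\xi_a,\qquad\sum_{a\in\Gamma(y)\cap A}e_B(a)\xi_a.
\]
The first two will be $O(\sqrt{\alpha dL})$, and the third will be $O(\norm{e_B}\sqrt{\alpha dL})$.

The vector $v_\omega$ has a coordinate for each triple $(i,B,y)$ with $i\in\{1,2\}$ and $y\in B\in\mathcal B$. This coordinate is $(\beta d)^{-1/2}$ if $\omega$ is the image of a vertex of $A_i$ adjacent to $y$, and is zero otherwise. Thus $|v_\omega|^2\le4F$. For $x\in X$, the form
\[
\sum_{y\in\Gamma(x)\cap B}\ \sum_{a\in\Gamma(y)\cap A}\xi_a
\]
is indirect with $|r|=O(\beta d)$, so it will be $O(\beta d\sqrt L)$. Each variable occurs in $O(Fd^2)$ forms.

Let $A'$ have density $\alpha'$. Up to a sign, the three direct forms divided by $\alpha'd$ equal $e_{A'}-e_A$, $\zeta_{A'}-\zeta_A$ and $g_{B,A'}-g_{B,A}$. The indirect form divided by $\alpha'\beta d^2$ equals $\pm(g_{A',B}-g_{A,B})$. This proves \eqref{incr}.

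For the last assertion, let $\mathcal B$ contain all cells of the family on the other side. We have $\delta_A\le(1-p_0/2)\delta_{A'}$. So, in passing from $A$ to $A'$, the permitted bounds on $e$, $\zeta$, $g_{\cdot,B}$ and $g_{B,\cdot}$ grow by at least $p_0/2$ times
\[
K\delta_{A'},\qquad K\delta_{A'},\qquad K^2\delta_{A'}^2,\qquad K^2\delta_{A'}\delta_B,
\]
respectively. For large $K$ these increases exceed the errors in \eqref{incr}.
\end{proof}

A balanced pair becomes regular, to second order, after one step of matrix scaling.

\begin{lemma}\label{weights}
Suppose that all degrees of $H$ are within $6$ of some $d'\in[0.9d,d]$. Let $A\subseteq X$ and $B\subseteq Y$ be cells of the same density $\alpha$ in a $K$-balanced family, and put $\delta=\delta_A$. Then the edges of $H[A,B]$ have weights with
\[
w(e)=\frac{1+O(\delta)}{\alpha d'},\qquad w(v)=1+O(\delta^2)\quad(v\in A\cup B).
\]
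\end{lemma}

\begin{proof}
Put $D=\alpha d'$, and write $d_B(x)=(1+h(x))D$ and $d_A(y)=(1+h(y))D$. Then $h(y)=(d/d')e_A(y)+O(1/d)=O(\delta)$, and likewise for $h(x)$. Let $w(xy)=(1-h(x)-h(y))/D$. For $x\in A$,
\[
w(x)=1-h(x)^2-\frac1D\sum_{y\in\Gamma(x)\cap B}h(y)=1-h(x)^2-(d/d')^2g_{A,B}(x)+O(1/d).
\]
This is $1+O(\delta^2)$. The calculation for $B$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
Constants in this proof may depend on $T$. We verify the hypothesis of Lemma \ref{reduce} with $a=1$. By \textbf{F1}, let $H$ be $d$-regular and bipartite, and let $Z=\emptyset$. Starting from $\{X,Y\}$, repeated use of Lemma \ref{split} partitions the sides into cells $X_i$ and $Y_j$, for $i,j\in\mathbb Z_t$, of density $1/t$, which form a $K$-balanced family.

Let $D$ be the largest multiple of $2(t-1)$ not exceeding $d/(2t)$. For each pair $(X_i,Y_j)$, multiply the weights of Lemma \ref{weights} by $D-C'L$, where $C'$ is a large constant. The edge weights are then at most $1$, and the vertex weights lie in $[D-O(L),D]$. By \textbf{F2}, the pair has a spanning subgraph $H_{ij}$ with all degrees in $[D-O(L),D]$. By K\H{o}nig's theorem, $H_{ij}$ splits into $D$ matchings.

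As in \cite{BFKL}, we now lift a packing of a graph of bounded size. Two disjoint copies of $T$, placed in opposite orientations, form a spanning forest of $K_{t,t}$. Consider its $t^2$ images under independent cyclic shifts of the two sides. Every edge of $K_{t,t}$ lies in exactly $2(t-1)$ of them. Take each image $D/(2(t-1))$ times, and replace the $D$ occurrences of the edge $ij$ by the $D$ matchings of $H_{ij}$.

Each graph obtained in this way has a locally injective homomorphism to the two copies of $T$. Such a map takes non-backtracking walks to paths, so it is injective on components, and the graph is a $T$-forest. We have found $N=t^2D/(2(t-1))\ge d/10$ edge-disjoint $T$-forests. Together they contain at least $tD-O(L)=\rho N-O(L)$ edges at every vertex, as required.
\end{proof}

\section{Proof of Theorem \ref{paths}}

By Theorem \ref{trees} we may assume that $k\ge1000$. All constants in this section are absolute. We use Lemma \ref{split} with $F=10^4$ and $p_0=10^{-4}$, and we fix an integer $m$ with $1000\le m\le d/L^2$.

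We shall remove forests of paths with at most $m$ vertices one at a time, keeping the remaining graph nearly regular. A similar strategy was used for unrestricted paths in \cite{CDG}. Here a fraction $2/m$ of the vertices must be ends in every forest, and we prescribe these ends so that all vertices serve equally often. A few other vertices will also miss an edge. We use $Z$ to stop this from happening repeatedly at the same vertex.

\begin{lemma}\label{match}
Under the assumptions of Lemma \ref{weights}, $H[A,B]$ has a matching that covers $(A\cup B)\cap Z$, and such that every vertex of $H$ has $O(L)$ uncovered neighbors in $A\cup B$.
\end{lemma}

\begin{proof}
By \textbf{F3} and symmetry, it suffices to satisfy the conditions concerning $A$. Take $w$ from Lemma \ref{weights}, and a positive $\varepsilon=O(\delta^2)$ with $|w(v)-1|\le\varepsilon$ for all $v\in A\cup B$. By the bound on $\zeta_A$, each $y\in B$ sends weight at least $1/2$ to $A\setminus Z$. Rescale the weights at each $x\in A$ to have total $1$ if $x\in Z$, and total $1-4\varepsilon$ otherwise. The total at $y$ is then at most $(1+\varepsilon-2\varepsilon)/(1-\varepsilon)=1$.

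By \textbf{F2}, the new weights are a convex combination of matchings, all of which cover $A\cap Z$. Approximating the coefficients by dyadic rationals gives a list of $2^j$ such matchings, in which each $x\in A$ is missed at most $5\varepsilon2^j$ times. For $y\in Y$, let $b(y)$ count the pairs consisting of a matching in the list and a vertex of $\Gamma(y)\cap A$ that it misses. Then $b(y)\le10\varepsilon\alpha d\,2^j=O(2^jL)$.

We halve the list by merging its members in pairs, in the manner of swap rounding \cite{CVZ}. To merge two matchings, keep their common edges, and in each component of their symmetric difference keep the edges of one of them. A vertex covered by both stays covered, and a vertex missed by both stays missed. Any other vertex is an end of a path component, and is missed under exactly one of the two choices for that path.

Encode the choice for each path $P$ by $\xi_P=\pm1/2$. The new value of $b(y)$ is then
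\[
b(y)/2+\sum_Pc_P\xi_P,\qquad\text{where }|c_P|\le2\text{ and }\sum_P|c_P|\le b(y).
\]
Each variable occurs in at most $2d$ of these forms. By Lemma \ref{round}, we can make every new value at most $b(y)/2+O(\sqrt{b(y)L})$, so that its square root is at most $\sqrt{b(y)/2}+O(\sqrt L)$. After $j$ halvings one matching remains, and $b(y)=O(L)$.
\end{proof}

Next we describe how a path on $m$ vertices is assembled from blocks. Let $q\in\{9,10\}$ have the same parity as $m$, and choose an odd $s_h$ with $|m-2-qs_h|\le10$. As long as $s_\ell>100$, choose an odd $s_{\ell-1}$ with $|s_\ell-9s_{\ell-1}|\le8$. Number these so that the last is $s_1$. Then $11\le s_1\le100$ and $h=O(L)$. The \emph{letters} on the various levels are
\[
S_0=\{1\},\qquad S_\ell=\{s_\ell-2,s_\ell,s_\ell+2\}\quad(1\le\ell\le h),\qquad S_{h+1}=\{m\}.
\]
To each letter $s$ above level $0$ we assign a \emph{word}, as follows.
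\begin{itemize}
\item For $s\in S_1$, the word consists of $s$ ones.
\item For $s\in S_\ell$ with $2\le\ell\le h$, it consists of nine letters of $S_{\ell-1}$ with sum $s$, and uses all three of them.
\item For $s=m$, it consists of $q$ letters of $S_h$ with sum $m-2$, using all three of them, together with a special letter $*$ at each end. The letter $*$ stands for one vertex.
\end{itemize}
Such words exist. After using each of the three letters once, we have at least six positions left, and these can correct any even discrepancy of size at most $12$.

Expand $m$ by substituting words for letters repeatedly, and let $n(\ell,s)$ be the number of occurrences of $s$ on level $\ell$. Thus $n(h+1,m)=1$, $n(0,1)=m-2$, and
\begin{equation}\label{counts}
n(\ell,s)=\sum_{(s',i)}n(\ell+1,s'),
\end{equation}
where the sum is over the pairs for which $s'\in S_{\ell+1}$ and the $i$th letter of the word of $s'$ is $s$. There are at most $306$ terms. Counts on the same level differ by a factor of at most $10$, because the words above level $1$ use all three letters. So every term is at least a $p_0$-fraction of the sum.

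Let $R_X\subseteq X$ and $R_Y\subseteq Y$ be cells of density $2/m$, and let $R=R_X\cup R_Y$. Let $I_X$ and $I_Y$ be their complements, with density $1-2/m$. We grow a linear forest whose components are directed paths.

On level $\ell\le h$ we maintain, for each $s\in S_\ell$ and each side of $H$, a \emph{class} of components with at most $s$ vertices. The class has two cells on that side, both of density $n(\ell,s)/m$. Its \emph{head cell} consists of the first vertices of some of its components, and its \emph{tail cell} consists of the last vertices of some of them. On level $0$ the two classes consist of the isolated vertices of $I_X$ and of $I_Y$, and the head and tail cells both equal the whole class. In the same way, $R_X$ and $R_Y$ are the classes of the letter $*$. They stay in our family of cells, untouched, until level $h$.

\begin{procedure}\label{forest}
For $\ell=0,\dots,h$, carry out these steps.
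\begin{enumerate}
\item[\textbf{P1}] Using Lemma \ref{split} repeatedly, with $\Omega$ a set of components, divide each class on level $\ell$ into subclasses. There is one subclass for each pair $(s',i)$ in \eqref{counts}, and its cells have density $n(\ell+1,s')/m$. If $\ell=h$, also divide each class of $*$ into two subclasses of density $1/m$, one for each end of the top word.
\item[\textbf{P2}] For each $s'\in S_{\ell+1}$ and each side, form the sequence of subclasses $(s',1),(s',2),\dots$, taking them alternately from that side and from the other. Add a matching from Lemma \ref{match} between the tail cell of each subclass and the head cell of the next.
\item[\textbf{P3}] If $\ell<h$, each sequence gives a class on level $\ell+1$. Its head cell is the head cell of the first subclass, and its tail cell is the tail cell of the last. Its members are the components that meet these two cells. Drop all other cells except $R_X$ and $R_Y$.
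\end{enumerate}
\end{procedure}

Call a vertex \emph{deficient} if it lies in $R$ and has degree $0$ in the resulting forest, or lies outside $R$ and has degree less than $2$.

\begin{lemma}\label{one}
Suppose that all degrees of $H$ are within $6$ of some $d'\in[0.9d,d]$, and that $\{R_X,R_Y,I_X,I_Y\}$ is $K$-balanced, where $K\ge K_0$. Then Procedure \ref{forest} produces a forest of paths with at most $m$ vertices, in which the vertices of $R$ have degree at most $1$. No vertex of $Z$ is deficient, and every vertex has at most $C_1L^2$ deficient neighbors, where $C_1=C_1(K)\ge1$.
\end{lemma}

\begin{proof}
In \textbf{P1} we split off one subclass at a time, discarding each cell once it has been split. By the remark after \eqref{counts}, all splitting ratios lie in $[p_0,1-p_0]$. There are never more than $F$ cells, and all densities are at least $1/m$. Hence the family stays $K$-balanced. The cells matched in \textbf{P2} have equal densities and lie on opposite sides, so Lemma \ref{match} applies to them. All words below the top have odd length, so the two cells of a new class lie on the same side.

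Every subclass occurs in exactly one sequence. A new component consists of old components from consecutive subclasses of one sequence, at most one from each, joined in order. It is therefore a directed path with at most $s'$ vertices. If it meets the new head cell or tail cell, it does so in its first or last vertex, respectively. Thus the stated structure is maintained.

A vertex outside $R$ is offered to a matching exactly once as a member of a head cell, and exactly once as a member of a tail cell. A vertex of $R$ is offered exactly once in total. So the deficient vertices are those missed by a matching to which they were offered. There are $O(h+1)=O(L)$ matchings, and Lemma \ref{match} gives the remaining assertions.
\end{proof}

We now choose the sets $R$. They cannot all be fixed in advance, since removing forests would spoil their balance. We therefore split cells only when they are about to be used. A \emph{task} $(A,B,N)$ consists of a positive integer $N$ and cells $A\subseteq X$, $B\subseteq Y$ of density $2N/m$.

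\begin{procedure}\label{cycle}
The input is $H$ and a set $Z_0$ with $d_{Z_0}(v)\le d/10$ for all $v$. Lemma \ref{split} is always applied in the current graph, with $Z=Z_0$.
\begin{enumerate}
\item[\textbf{Q1}] Write $m=N_1+N_2+N_3$ with the terms as equal as possible. Using Lemma \ref{split}, and keeping $X$ and $Y$ in the family, partition each side into three cells of densities $1-2N_j/m$. The complements of the two $j$th cells, together with $N_j$, form a task. Execute the three tasks in order.
\item[\textbf{Q2}] To execute $(A,B,N)$ with $N\ge2$, put $p=\lfloor N/2\rfloor/N$. Split $A$ into $A',A''$ with $\mathcal B=\{B,Y\}$, and then split $B$ into $B',B''$ with $\mathcal B=\{A',A'',X\}$. Execute $(A',B',\lfloor N/2\rfloor)$, and then $(A'',B'',\lceil N/2\rceil)$.
\item[\textbf{Q3}] To execute $(A,B,1)$, set $R_X=A$ and $R_Y=B$, and remove a linear forest from $H$.
\end{enumerate}
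\end{procedure}

The procedure removes $m$ forests, and every vertex lies in $R$ for exactly two of them.

\begin{lemma}\label{schedule}
There is an absolute constant $K\ge K_0$ such that the following holds whenever step \textbf{Q3} is reached, whichever linear forests were removed before. The family $\{R_X,R_Y,I_X,I_Y\}$ is $K$-balanced in the current graph, with respect to every $Z$ that satisfies $Z\cap R\subseteq Z_0$ and $d_Z(v)\le d/10$ for all $v$.
\end{lemma}

\begin{proof}
If $A\subseteq X$ has density $\alpha$ and $A^c=X\setminus A$ has density $1-\alpha$, then
\begin{equation}\label{compl}
\begin{gathered}
(1-\alpha)e_{A^c}=-\alpha e_A,\qquad(1-\alpha)g_{A^c,B}=-\alpha g_{A,B},\\
(1-\alpha)g_{B,A^c}=g_{B,X}-\alpha g_{B,A}.
\end{gathered}
\end{equation}
For a task $(A,B,N)$ we follow the functions $e_A,e_B$ and $\zeta_A,\zeta_B$, and the four functions $g_{A,B},g_{B,A},g_{A,Y},g_{B,X}$. We refer to these three groups as $e$, $\zeta$ and $g$. When the tasks in \textbf{Q1} are created, Lemma \ref{split} and \eqref{compl} give $e=O(\sqrt{L/d})$ and $g=O(L/d)$. Also $\zeta\le1/6$, since the densities are at least $0.6$.

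Fix a task with $N=1$, and put $\delta=\delta_{R_X}=\sqrt{Lm/(2d)}$. Follow the chain of $O(L)$ tasks leading to it. Our functions change in two ways. We show along the chain that $e=O(\delta)$, which also justifies the assumption $\norm e\le1$ at every step.

First, $O(N)$ forests are removed between the creation and the execution of a task $(A,B,N)$. This deletes $O(N)$ edges at each vertex. With $\alpha=2N/m$, it changes $e$ by $O(N/(\alpha d))=O(m/d)$. In a sum defining $g$, every surviving term changes by $O(m/d)$, and $O(N)$ terms of size at most $1$ disappear. So $g$ also changes by $O(m/d)$, while $\zeta$ does not increase. Over the whole chain these changes total $O(Lm/d)=O(\delta^2)$.

Second, the splits change our functions according to \eqref{incr}. The densities decrease geometrically along the chain, so the values $\delta_{A'}$ have sum $O(\delta)$. Hence the splits contribute $O(\delta)$ to $e$ and $\zeta$, and $O(\delta^2)$ to $g$.

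When the task is executed, we therefore have $e=O(\delta)$, $g=O(\delta^2)$ and $\zeta\le1/6+o(1)$. This gives the required conditions for the pair $R_X,R_Y$. Now apply \eqref{compl} with $\alpha=2/m$, noting that $\alpha\delta^2=L/d$. It gives
\[
e_{I_X}=O(\sqrt{L/d}),\qquad g_{R_X,I_Y}=O(\delta^2),\qquad g_{I_X,R_Y}=O(L/d),\qquad g_{I_X,I_Y}=O(L/d),
\]
and the same bounds with the sides exchanged. Finally, $d_Z\le d/10$ gives $\zeta_{I_X},\zeta_{I_Y}\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paths}]
Here $\rho=2k/(k+1)$. Let $H$ be a $d$-regular bipartite graph. Take $K$ from Lemma \ref{schedule} and $C_1$ from Lemma \ref{one}, and put
\[
M=\left\lfloor\frac d{10C_1L^2}\right\rfloor,\qquad m=\min\{k+1,M\},\qquad N=m\lfloor M/m\rfloor\ge M/2.
\]
Run Procedure \ref{cycle} $N/m$ times. Let $W$ denote the set of vertices that have been deficient in some forest so far. Each run takes $Z_0$ to be the value of $W$ at its start. In step \textbf{Q3}, we remove the forest given by Lemma \ref{one} with
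\[
Z=(W\setminus R)\cup(Z_0\cap R).
\]

We check inductively that this is possible. At most $M$ forests are removed, so $d_W(v)\le MC_1L^2\le d/10$ throughout. Hence Lemma \ref{schedule} supplies the required balance.

For the degrees, consider a vertex from the first time it is deficient. It misses at most two edges at that time. Afterwards it can be deficient only as a member of $R$, and only during the same run, which costs at most two more edges. So after $i$ forests, including $j$ completed runs, every degree lies between $d-2i+2j$ and $d-2i+2j+6$. The $6$ accounts for at most two appearances in $R$ during the current run and at most four missed edges. Since $2i\le2M\le d/10$, Lemma \ref{one} applies.

At the end, the maximum degree is at most
\begin{equation}\label{gain}
d-2N+2N/m+4\le d-\rho N+6.
\end{equation}
Indeed, either $m=k+1$ and $2N-2N/m=\rho N$, or $m=M=N$. All the paths removed have at most $m-1\le k$ edges, and $N=\Theta(d/L^2)$.

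By \textbf{F1}, \eqref{gain} holds for every bipartite graph of maximum degree at most $d$. Apply it repeatedly, taking the integer part of its right side as the new value of $d$, until this value has halved. This takes $O(L^2)$ applications. It removes $N'\ge d/4$ forests in all, and leaves maximum degree at most $d-\rho N'+O(L^2)$. None of the constants depends on $k$, so Lemma \ref{reduce} with $a=2$ completes the proof.
\end{proof}

\end{document}
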